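\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}

\newcommand{\cS}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\new}{new}

\newcommand{\parameterizedproblem}[4]{
\smallskip
\noindent\fbox{\begin{minipage}{0.97\linewidth}
\textsc{#1} \hfill \textbf{Parameter:} #3\\
\textbf{Input:} #2\\
\textbf{Question:} #4
\end{minipage}}
\smallskip}

\begin{document}
\title{Containers, 0/1/all Constraints and Subexponential FPT Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Iwata, Wahlstr\"om and Yoshida used half-integral relaxations to solve node-deletion \textsc{Unique Label Cover} with $q$ labels in time $O^*(q^{2k})$, and \textsc{Group Feedback Vertex Set} in time $O^*(4^k)$, where $k$ is the number of deletions. We show that over any fixed label set or fixed finite group, these problems reduce in subexponential time to \textsc{Independent Set} on $O(k)$ vertices.

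The reduction rests on a container theorem for 0/1/all constraints. For every $\eps>0$, given a solution of size $k$, one can sample in polynomial time a set of $O(k)$ variables which contains an optimal solution with probability $\Omega(2^{-\eps k})$. The theorem and the reduction are unconditional. Together with the recently announced subexponential algorithms for 3-SAT, they give randomised $2^{o(k)}n^{O(1)}$-time algorithms for both problems, and also for \textsc{Odd Cycle Transversal}, \textsc{Almost 2-SAT}, and \textsc{Multiway Cut} with a bounded number of terminals.

The result does not extend to arbitrary groups given by an oracle. In that model we prove that $\Omega(2^k)$ queries are necessary.
\end{abstract}

\section{Introduction}

Many deletion problems ask for a few vertices whose removal lets the rest of a graph be labelled consistently. \textsc{Odd Cycle Transversal}, \textsc{Multiway Cut}, \textsc{Group Feedback Vertex Set} and \textsc{Unique Label Cover} all have this form, as does \textsc{Almost 2-SAT}. For a bounded number of labels they can be solved in time single-exponential in the number $k$ of deletions. The Exponential Time Hypothesis (ETH) appeared to leave only the base of the exponent open to improvement.

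In October 2026, two manuscripts gave algorithms for 3-SAT which run in time $2^{o(N)}$ on $N$ variables~\cite{Claude,OpenAI}. This removes the lower bound, but it does not by itself improve any of the algorithms. For that one needs a reduction to formulas with $O(k)$ variables, and the input graph may be much larger than $k$. We give such a reduction.

\subsection{LP-branching and its running times}
Iwata, Wahlstr\"om and Yoshida~\cite{IWY} showed that the problems above have persistent half-integral relaxations. By branching on these, they solved \textsc{Unique Label Cover} with $q$ labels in time $O^*(q^{2k})$ and \textsc{Group Feedback Vertex Set} (GFVS) in time $O^*(4^k)$, the latter even for groups given by an oracle. Here $O^*$ hides factors polynomial in the input size $n$. Iwata, Yamaguchi and Yoshida~\cite{IYY} made the dependence on $n$ linear and gathered the problems under the name \textsc{0/1/all Deletion}. Lee and Wahlstr\"om~\cite{LW} extended the $O^*(4^k)$ bound to biased graphs.

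Smaller bases are known in special cases, such as $2.3146^k$ for \textsc{Odd Cycle Transversal} and \textsc{Almost 2-SAT}~\cite{LNRRS}, $2^k$ for \textsc{Node Multiway Cut}~\cite{CPPW}, and $1.977^k$ for \textsc{Edge Bipartization}~\cite{PPW}. We know of no earlier $2^{o(k)}n^{O(1)}$-time algorithm for any of these problems, with or without the new results on 3-SAT.

\subsection{Satisfiability and containers}
For \textsc{Vertex Cover}, a kernel on $2k$ vertices turns a subexponential algorithm for 3-SAT into one with running time $2^{o(k)}n^{O(1)}$. The known kernels for cut problems~\cite{KW,KK} have superlinear size, and are too large for this purpose.

A weaker object is enough. Call a set of variables a \emph{container} if it includes the deleted variables of some optimal solution. A container of size $O(k)$ reduces the problem to \textsc{Independent Set} on $O(k)$ vertices, and we can afford to try $2^{\eps k}$ candidates for it.

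\subsection{Our results}
We show that, for every fixed number of labels and every $\eps>0$, a list of $O^*(2^{\eps k})$ random candidates of size $O(k)$ suffices (Theorem~\ref{thm:container}). With the 3-SAT algorithms of~\cite{Claude,OpenAI}, it follows that \textsc{0/1/all Deletion} with a fixed number of labels can be solved in randomised time $2^{o(k)}n^{O(1)}$ (Theorem~\ref{thm:main}). This replaces the $q^{2k}$ of~\cite{IWY} by $2^{o(k)}$ for every fixed $q$, and the $4^k$ by $2^{o(k)}$ for every fixed finite group. The same bound holds for the edge-deletion versions and for the special cases listed in Corollary~\ref{cor:apps}.

The 3-SAT algorithms are recent preprints, and we use them only in the last step, as a black box. Some such ingredient is unavoidable, since the conclusion itself refutes the randomised form of ETH.

The proof has two stages. The first finds a set of size $O(k)$ which contains all but $\eta k$ variables of an optimal solution, for any fixed $\eta>0$. It grows this set by probing from random starting points. A correct probe which meets a large new cut allows a cheap guess that raises a potential, and the other probes mark regions with small new boundary. The threshold for ``large'' needs to grow only logarithmically with the ratio between the size of the set and $k$, which is slow enough for the process to finish at linear size. The second stage finds the remaining variables by asking $O(k)$ yes/no questions about the solution. Very few of the answers are negative, so they can all be guessed.

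\subsubsection{Unbounded label sets}
The strongest statement one could hope for is a $2^{o(k)}n^{O(1)}$ bound in the full generality of~\cite{IWY}. For \textsc{Unique Label Cover} this would imply FPT${}={}$W[1] (up to randomisation), because the problem is W[1]-hard when $q$ is part of the input~\cite{CCHPP}. For GFVS with an oracle we show that it is false: $\Omega(2^k)$ queries are needed (Theorem~\ref{thm:oracle}). We do not improve the $O^*(4^k)$ upper bound in the oracle model, nor for \textsc{Subset Feedback Vertex Set}, whose encoding needs a large group.

\subsection{Related work}
The closest work is that of Kundu, Panolan, Saurabh, Xue and Zehavi~\cite{KPSXZ}. They derive subexponential parameterized algorithms from the new SAT algorithms for \textsc{Vertex Cover}, $d$-\textsc{Hitting Set}, \textsc{Cluster Editing} and other problems, and announce one for \textsc{Feedback Vertex Set}. The pattern of reducing to few instances of linear size goes back to the sparsification lemma~\cite{IPZ}. The word ``container'' comes from the method begun by Kleitman and Winston~\cite{KWin}, which Koana, Kumabe and Nederlof~\cite{KKN} recently applied to \textsc{Set Cover} and Hamiltonicity.

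The cut-covering sets of Kratsch and Wahlstr\"om~\cite{KW} are single sets of polynomial size which contain many minimum cuts. Our theorem trades the single set for subexponentially many of linear size. We also use iterative compression~\cite{RSV} and the pushing arguments behind important separators~\cite{Marx,CLL}. Lemmas~\ref{lem:min} and~\ref{lem:exchange} adapt the normalised cuts and the persistence property of~\cite{IWY} to a different cost function.

\section{Preliminaries}

\subsection{0/1/all constraints}
Fix a label set $[q]=\{1,\ldots,q\}$. A \emph{0/1/all constraint}~\cite{CCJ} on distinct variables $u,v$ is either $(v=\pi(u))$ for a permutation $\pi$ of $[q]$, or $(u=\alpha\lor v=\beta)$ for labels $\alpha,\beta$. Several constraints on one pair are allowed. We study the following problem.

\parameterizedproblem{0/1/all Deletion}{A set $V$ of variables, each with a list of labels from $[q]$, a set of 0/1/all constraints, and an integer $k$.}{$k$}{Is there a set $X\subseteq V$ with $|X|\le k$ such that $V\setminus X$ can be labelled from the lists, satisfying every constraint that has both its variables outside $X$?}

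\subsection{Literals and regions}
A \emph{literal} is an element of $L=V\times[q]$. It is \emph{permitted} if its label is in the list of its variable. Two distinct literals of the same variable are \emph{rivals}. For $T\subseteq V$ we write $L_T=T\times[q]$, and for $A\subseteq L$ we write $V(A)$ for the set of variables of the literals in $A$.

The \emph{implication graph} is a digraph on $L$. A constraint $(v=\pi(u))$ gives arcs in both directions between $(u,\alpha)$ and $(v,\pi(\alpha))$, for each $\alpha$. A constraint $(u=\alpha\lor v=\beta)$ gives arcs $(u,\alpha')\to(v,\beta)$ for $\alpha'\ne\alpha$, and $(v,\beta')\to(u,\alpha)$ for $\beta'\ne\beta$. We say that the tail of an arc \emph{implies} its head, and let $I(A)$ be the set of literals implied by members of $A$. Both types of constraint have the following symmetry:
\begin{equation}\label{eq:sym}
\text{if $\ell$ implies $\ell'$, then every rival of $\ell'$ implies a rival of $\ell$.}
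\end{equation}

A \emph{region} is a set $W$ of permitted literals none of which has a rival in $W\cup I(W)$. Thus regions are the partial labellings which violate no list and no constraint, and subsets of regions are regions. The \emph{deletion set} of a region $R$ is $X(R)=V\setminus V(R)$. We call $R$ and $X(R)$ \emph{optimal} if $|X(R)|$ is minimum. A set of variables is \emph{feasible} if it contains some deletion set. We often use that
\begin{equation}\label{eq:exit}
I(R)\setminus R\subseteq L_{X(R)}\qquad\text{for every region }R.
\end{equation}

For regions $W$ and $R$, define
\[
W\circ R=W\cup\{\ell\in R:\ \ell\text{ has no rival in }W\cup I(W)\}.
\]
By~\eqref{eq:sym}, a literal of the second set implies no rival of a literal of $W$. Hence $W\circ R$ is a region. It satisfies
\begin{equation}\label{eq:comp}
X(W\circ R)\subseteq (X(R)\setminus V(W))\cup V(I(W)\setminus W).
\end{equation}

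\subsection{Subexponential satisfiability}
The following result is announced in~\cite{Claude,OpenAI}; see also~\cite{MIT,KPSXZ} for its statement. We need only that the exponent is $o(N)$.

\begin{theorem}[\cite{Claude,OpenAI}]\label{thm:sat}
Satisfiability of a 3-CNF formula with $N$ variables can be decided in time $2^{O(N\log\log N/\sqrt{\log N})}$ times a polynomial in the length of the formula.
\end{theorem}

It follows that a maximum independent set of an $N$-vertex graph can be found in time $2^{o(N)}$. Use one variable per vertex, one clause per edge and a counting circuit of size $O(N)$, and apply self-reduction~\cite{IPZ,KPSXZ}.

\section{A Cut Relaxation and Persistence}

For $T\subseteq V$ and $A\subseteq L$, define the \emph{boundary} of $A$ and its size by
\[
N_T(A)=I(A)\setminus(A\setminus L_T),\qquad d_T(A)=|N_T(A)|.
\]
Thus an implied literal of a variable in $T$ is always counted, even if it belongs to $A$. We drop the subscript when $T=\emptyset$. Since $d_T(A)=|I(A)\cup(A\setminus L_T)|-|A\setminus L_T|$, the function $d_T$ is submodular. It takes the place of the half-integral relaxation of~\cite{IWY}.

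\begin{lemma}\label{lem:min}
Given $T\subseteq V$, a region $Y$ and a set $U\supseteq Y$ of literals, one can find in polynomial time a region $W$ with $Y\subseteq W\subseteq U$ which minimises $d_T$, and which is inclusion-maximal among the minimisers.
\end{lemma}
\begin{proof}
Remove from $U$ every literal which is not permitted, is a rival of a literal of $Y$, or implies such a rival. No region containing $Y$ uses these literals. Find a set $A$ with $Y\subseteq A\subseteq U$ minimising the submodular function $d_T$. Let $W$ consist of the literals of $A$ with no rival in $A\cup I(A)$. Then $W$ is a region containing $Y$.

We check that $d_T(W)\le d_T(A)$, one variable at a time. Let $\ell'\in N_T(W)\setminus N_T(A)$, with variable $v$. Then $v\notin T$ and $\ell'\in A\setminus W$, and some $\ell\in W$ implies $\ell'$. By~\eqref{eq:sym}, no rival of $\ell'$ lies in $A$, since it would imply a rival of $\ell$. Also by~\eqref{eq:sym}, no literal of $W$ implies a rival of $\ell'$, since $\ell'\in A$ would then imply a rival of that literal. So $\ell'$ is the only literal of $v$ in $N_T(W)$. As $\ell'\notin W$, it has a rival in $I(A)$, and this rival lies in $N_T(A)$.

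To make $W$ maximal, repeatedly try adding one literal to it and minimising again, and keep the result if the minimum is unchanged.
\end{proof}

The next lemma is our form of persistence.

\begin{lemma}\label{lem:exchange}
Let $T\subseteq V$, let $R$ be an optimal region, and let $W$ be a region with $d_T(W)\le d_T(W\cap R)$. Then $W\circ R$ is optimal.
\end{lemma}
\begin{proof}
Put $X^+=X(W\circ R)\setminus X(R)$ and $X^-=X(R)\cap V(W)$, so that $|X(W\circ R)|=|X(R)|+|X^+|-|X^-|$. If $v\in X^+$, then the literal of $v$ in $R$ has a rival in $I(W)\setminus W$. This rival lies in $N_T(W)$ but not in $I(R)$. Hence $|N_T(W)\setminus N_T(W\cap R)|\ge|X^+|$.

A literal of $N_T(W\cap R)\setminus N_T(W)$ lies in $W\setminus R$ and is implied by $R$, so by~\eqref{eq:exit} its variable is in $X^-$. As $W$ has at most one literal per variable, there are at most $|X^-|$ such literals. Therefore $|X^+|-|X^-|\le d_T(W)-d_T(W\cap R)\le0$.
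\end{proof}

Finally, every feasible set is linked to every optimal deletion set.

\begin{lemma}\label{lem:link}
Let $T$ be feasible, let $R$ be optimal and let $X=X(R)$. There are paths $P_x$, for $x\in X\setminus T$, in the implication graph such that $P_x$ starts in $R\cap L_T$, ends in a literal of $x$, and has its inner literals in $R\setminus L_T$. Distinct paths use disjoint sets of variables.
\end{lemma}
\begin{proof}
Take the digraph on $R\cup L_{X\setminus T}$ formed by the arcs with tails in $R$, and merge the literals of each $x\in X\setminus T$ into one sink. Its nodes correspond to distinct variables. It suffices to find $|X\setminus T|$ disjoint paths from $R\cap L_T$ to the sinks, since each can be shortened to start at its last literal in $L_T$.

If there are no such paths, Menger's theorem gives a set $\Sigma$ of fewer than $|X\setminus T|$ variables which meets every path from $R\cap L_T$ to a sink. Let $K$ be the set of literals reachable from $(R\cap L_T)\setminus L_\Sigma$ inside $R\setminus L_\Sigma$. Both $V(I(K)\setminus K)$ and $T\setminus V(K)$ are contained in $\Sigma\cup(X\cap T)$. Let $Q$ be a region with $X(Q)\subseteq T$. By~\eqref{eq:comp}, $X(K\circ Q)\subseteq\Sigma\cup(X\cap T)$, which is smaller than $X$. This is a contradiction.
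\end{proof}

\section{Approximate Containers}\label{sec:approx}

In this section we enlarge a feasible set so that it takes in a constant fraction of the part of a solution which it misses.

\begin{lemma}\label{lem:enlarge}
Fix $q$, $a\ge1$ and $\eta,\eps>0$. There are constants $b,k_0$ and a randomised polynomial-time algorithm with the following property. It receives an integer $k\ge k_0$, an instance whose optimum is at most $k$, and a feasible set $T$ with $|T|\le ak$. It returns $T'\supseteq T$ with $|T'|\le bk$. For every optimal deletion set $X$, with probability at least $\frac14 2^{-\eps k}$ there is an optimal deletion set $X'\supseteq X\cap T$ with
\[
|X'\setminus T'|\le\max\{\eta k,\ \tfrac58|X\setminus T|\}.
\]
\end{lemma}

We may replace $X$ by an optimal deletion set whose intersection with $T$ contains $X\cap T$ and is inclusion-maximal. Put $r=|X\setminus T|$, and assume $r>\eta k$, as otherwise $X'=X$ will do. Fix a region $R^*$ with $X(R^*)=X$, and let $\cS$ be the family of optimal regions $R$ with $R\cap L_T=R^*\cap L_T$. This family is used only in the analysis. Call $T'$ \emph{successful} if $|X(R)\setminus T'|\le 5r/8$ for some $R\in\cS$.

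For $R\in\cS$ and a region $W$, we have
\begin{equation}\label{eq:class}
W\cap L_T\subseteq R\ \text{ and }\ d_T(W)\le d_T(W\cap R)\quad\Longrightarrow\quad W\circ R\in\cS.
\end{equation}
Indeed, $W\circ R$ is optimal by Lemma~\ref{lem:exchange}, and it still deletes $X\cap T$. By maximality it deletes no other variable of $T$, and it changes no label on $T$.

\subsection{States and their potential}
For a region $Y$, let $\cl(Y)$ be the region given by Lemma~\ref{lem:min} with $U=Y\cup L_{V\setminus T}$. A region of this form is a \emph{state}. A state is \emph{good} if it is contained in a member of $\cS$. We need two facts.
\begin{enumerate}
\item[(S1)] If $Y\subseteq R\in\cS$, then $\cl(Y)$ is good and $d_T(\cl(Y))\le q(a+1)k$.
\item[(S2)] If $W_0$ is a state and $W\supseteq W_0$ is a region, then $d_T(W)\ge d_T(W_0)$. The inequality is strict if $W\setminus W_0\not\subseteq L_T$.
\end{enumerate}
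For (S1), compare $\cl(Y)$ with $\cl(Y)\cap R$ and apply~\eqref{eq:class}. Then compare it with $Y\cup(R\setminus L_T)$, whose boundary lies in $L_{T\cup X(R)}$. For (S2), the region $W_0\cup(W\setminus L_T)$ competes in the minimisation which produced $W_0$, and its boundary is contained in that of $W$.

Let $W$ be a good state. A literal $\ell\in N_T(W)$ is \emph{stuck} if $\ell\in L_T$ or if no member of $\cS$ contains $W\cup\{\ell\}$. A stuck literal remains in the boundary, and remains stuck, in every good state containing $W$. Define
\[
\Phi(W)=d_T(W)+|\{\ell\in N_T(W):\ell\text{ is stuck}\}|.
\]
Then $0\le\Phi(W)\le\Phi_{\max}:=2q(a+1)k$.

The algorithm keeps a current state $W_0$. For $W\supseteq W_0$, write $\new(W)=N_T(W)\setminus N_T(W_0)$. A large new boundary can be turned cheaply into potential.

\begin{lemma}\label{lem:advance}
Let $W_0\subseteq W$ be good states with $|\new(W)|\ge m\ge 2t$. There is a randomised polynomial-time procedure which, with probability at least $4^{-t^2/m}/(t+1)$, returns a good state of potential at least $\Phi(W_0)+t$.
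\end{lemma}
\begin{proof}
Put $W^0=W$. For $0\le i<t$, pick $\ell\in\new(W^i)$ uniformly and let $W^{i+1}=\cl(W^i\cup\{\ell\})$. If this is undefined, let $W^{i+1}=W^i$. Return one of $W^0,\ldots,W^t$, chosen uniformly.

Along this chain $d_T$ does not decrease, by (S2), and the part of the boundary shared with $W_0$ can only shrink. Hence $|\new(W^i)|\ge m$ for all $i$. Suppose that $W^i$ is good and $\Phi(W^i)<\Phi(W_0)+t$. Then fewer than $t$ literals of $\new(W^i)$ are stuck, so $\ell$ is not stuck with probability at least $1-t/m$. In that case $W^{i+1}$ is good by (S1), and $d_T(W^{i+1})>d_T(W^i)$ by (S2). After $t$ such steps the potential has risen by at least $t$. So some $W^i$ is as required with probability at least $(1-t/m)^t\ge4^{-t^2/m}$.
\end{proof}

\subsection{Exploring from a state}
We first fix the constants. Put
\[
\gamma=\min\Bigl\{1,\frac{\eps}{2q(a+1)}\Bigr\},\qquad \kappa=\frac{\eta}{16q(q+1)(a+1)}.
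\]
Choose an integer $t_1$ so large that, with $t_j=jt_1$,
\begin{equation}\label{eq:t}
\frac{\kappa\,2^{-2j-1}}{t_j+1}\ge 2^{-\gamma t_j/2}\qquad\text{for all }j\ge1.
\end{equation}
Put $m_j=\lceil4/\gamma\rceil t_j$, and choose $J$ with $\sum_{j=1}^J1/j>64q(q+1)m_1$. Finally, let $k_0=m_1$ and $z_j=2^{j-1}(q+1)(a+1)k$. Note that $z_j\ge m_j$.

Let $W_0$ be a state with $d_T(W_0)\le q(a+1)k$. An \emph{exploration} maintains a set $C$ of variables and a collection of \emph{stored} regions, whose union is denoted by $M$. Initially only $W_0$ is stored, and $C=T\cup V(N_T(W_0))$, so that $|C|\le z_1$.

A \emph{probe} from a literal $s$ with threshold $m$ builds a chain $Y_0\subset Y_1\subset\cdots$, starting from $Y_0=W_0\cup\{s\}$. Say that $Y_i$ \emph{overflows} if it is not a region or if $|\new(\cl(Y_i))|>m$. If $Y_i$ does not overflow and $I(Y_i)$ has a literal outside $Y_i\cup M\cup L_C$, add one such literal to obtain $Y_{i+1}$. Otherwise the chain ends. If some $Y_i$ did not overflow, take the last one, store $W=\cl(Y_i)$, and add $V(\new(W))$ to $C$.

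The exploration has $J$ \emph{epochs}. Epoch $j$ consists of $\lfloor z_j/m_j\rfloor$ probes with threshold $m_j$, each from a uniformly random literal of the current set $L_C$. Thus $|C|\le z_{j+1}$ throughout epoch $j$. At all times, every stored region $W$ satisfies
\begin{equation}\label{eq:stored}
W_0\subseteq W,\qquad |\new(W)|\le m_J,\qquad I(W)\subseteq W\cup L_C.
\end{equation}

Now suppose that $W_0$ is good. Fix $R\in\cS$ containing $W_0$, and fix the $r$ paths $P_x$ given by Lemma~\ref{lem:link} for $T$ and $R$. The \emph{anchor} of $P_x$ is its last literal in $L_C$. The path is \emph{finished} if $x\in C$ or its anchor lies in $M$. In the second case, by~\eqref{eq:stored}, any stored region which contains the anchor contains the whole rest of the path. Hence a finished path stays finished.

\begin{lemma}\label{lem:dichotomy}
At least one of the following holds.
\begin{enumerate}
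\item With probability at least $1/2$, fewer than $r/4$ paths are unfinished at the end of the exploration.
\item For some $j\le J$, a uniformly chosen probe of epoch $j$ overflows at a subset of $R$ with probability at least $\kappa2^{-j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a probe \emph{useful} if it starts from the anchor $s$ of an unfinished path. Such an anchor lies in $R$.

\begin{claim}
At most $(q+1)r$ useful probes fail to overflow at a subset of $R$.
\end{claim}
\begin{proof}
Consider such a probe, and suppose first that all its sets $Y_i$ lie in $R$. Then it ends without overflow, at a set $Y_i$ with $I(Y_i)\subseteq Y_i\cup M\cup L_C$. No literal of the path after $s$ is in $L_C$. By induction along the path, using~\eqref{eq:stored}, all these literals lie in $Y_i\cup M$. The path is therefore finished once $\cl(Y_i)$ is stored. This happens at most $r$ times.

Otherwise, let $\ell$ be the first literal outside $R$ which the probe adds, say to $Y_i$. By~\eqref{eq:exit}, $\ell\in L_{X(R)\setminus T}$, and $\ell\notin M\cup L_C$ before the probe. The set $Y_i$ did not overflow, so the probe stores a region containing it. By~\eqref{eq:stored}, $\ell\in M\cup L_C$ afterwards. This happens at most $qr$ times.
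\end{proof}

Assume that the first alternative fails. Then before each probe, with probability more than $1/2$, at least $r/4$ paths are unfinished. Their anchors are distinct, so each probe of epoch $j$ is useful with probability at least $p_j=r/(8qz_{j+1})$. Note that $p_j/2\ge\kappa2^{-j}$. If the second alternative fails as well, then the expected number of probes counted in the claim is at least
\[
\sum_{j=1}^J\Bigl\lfloor\frac{z_j}{m_j}\Bigr\rfloor\frac{p_j}2
\ \ge\ \sum_{j=1}^J\frac{z_j}{2jm_1}\cdot\frac{r}{16qz_{j+1}}
\ =\ \frac r{64qm_1}\sum_{j=1}^J\frac1j\ >\ (q+1)r.
\]
This contradicts the claim.
\end{proof}

\subsection{From finished paths to deleted variables}
A finished path ends in $L_C$ or inside a stored region. In the latter case we locate its end by a bounded search, at the price of changing the solution.

\begin{lemma}\label{lem:post}
At the end of an exploration one can compute in polynomial time a set $T'\supseteq C$ with $|T'|\le bk$, for a constant $b$. If $W_0$ is good and fewer than $r/4$ paths are unfinished, then $T'$ is successful.
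\end{lemma}
\begin{proof}
Put $m=m_J$. For each $s\in M\cap L_C$, choose a stored region $W\ni s$ and let $U=W_0\cup\{s\}\cup(W\setminus L_T)$. We build a tree whose nodes are subsets of $U$, with root $W_0\cup\{s\}$. For a node $Y$, let $K(Y)$ be the region given by Lemma~\ref{lem:min} for $Y$ and $U$. The children of $Y$ are the sets $Y\cup\{\ell\}$ with $\ell\in N_T(K(Y))\cap(W\setminus L_T)$. Let $T'$ consist of $C$ and the variables of $N_T(K(Y))$, over all nodes $Y$ of all the trees.

\begin{claim}
Each tree has at most $(m+1)^m$ nodes, and each node contributes at most $m$ variables outside $C$.
\end{claim}
\begin{proof}
Let $B=N_T(W)\cap N_T(W_0)$, and note that $B\subseteq L_C$. For every node $Y$ we have $B\subseteq N_T(K(Y))$ and
\[
d_T(K(Y))\le d_T(U)\le d_T(W)\le|B|+m.
\]
As $B$ is disjoint from $W\setminus L_T$, a node has at most $m$ children, and it contributes at most $m$ new variables. Moreover, $d_T(K(Y))$ increases strictly from a node to its child. Otherwise $K(Y)\cup K(Y\cup\{\ell\})$, which is a region since it lies in $W$, would by submodularity be a minimiser for $Y$ larger than $K(Y)$. So the depth is at most $m$.
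\end{proof}

Thus $|T'|\le z_{J+1}(1+qm(m+1)^m)$, which defines $b$.

Among the regions $R'\in\cS$ with $W_0\subseteq R'$ and $X(R')\subseteq X(R)\cup T'$, choose one which minimises $u=|X(R')\setminus T'|$. Call a path \emph{intact} if all its literals except the last lie in $R'$.

\begin{claim}
If $x\in X(R')\setminus T'$, then $P_x$ is unfinished or not intact.
\end{claim}
\begin{proof}
Note that $x\in X(R)\setminus T$, so $P_x$ is defined. Suppose that it is finished and intact. Let $s$ be its anchor and $\ell^*$ its last literal. As $x\notin C$, we have $s\in M$, and the part of $P_x$ from $s$ onwards lies in the set $U$ chosen for $s$.

Descend the tree of $s$ as follows. While $\ell^*\notin K(Y)\cup N_T(K(Y))$, add to $Y$ the first literal after $s$ on $P_x$ which is outside $K(Y)$. This gives a child of $Y$, and the added literal is not $\ell^*$. We therefore stop at a node $Y\subseteq R'$ such that $K=K(Y)$ has $\ell^*\in K\cup N_T(K)$. Since $x\notin T'$, in fact $\ell^*\in K$.

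The set $K\cap R'$ competes in the minimisation defining $K$, and $K\cap L_T\subseteq Y\subseteq R'$. By~\eqref{eq:class}, $K\circ R'\in\cS$. This region contains $W_0$, and by~\eqref{eq:comp} its deletion set lies in $(X(R')\setminus\{x\})\cup T'$. This contradicts the choice of $R'$.
\end{proof}

Every path starts in $R\cap L_T=R'\cap L_T$. If it is not intact, then by~\eqref{eq:exit} its first literal outside $R'$ belongs to a variable of $X(R')\setminus X(R)$. Distinct paths give distinct variables. All of them lie in $(X(R')\setminus T)\cap T'$, a set of size $r-u$. Hence $u\le r/4+(r-u)$, that is, $u\le5r/8$.
\end{proof}

\subsection{Choosing the state}
We can now assemble the algorithm.

\begin{proof}[Proof of Lemma~\ref{lem:enlarge}]
Start with $W_0=\cl(\emptyset)$, which is good by (S1). In each round, run an exploration from $W_0$ and then make a random choice.
\begin{itemize}
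\item With probability $1/2$, return the set $T'$ of Lemma~\ref{lem:post}.
\item With probability $2^{-j-1}$, for each $j\le J$, choose a probe of epoch $j$ uniformly. If it overflowed at a region $Y$, apply the procedure of Lemma~\ref{lem:advance} to $\cl(Y)$ with $t=t_j$ and $m=m_j$. Begin a new round with the result as $W_0$.
\end{itemize}
In every other case return $T$. Do so also if $d_T(W_0)>q(a+1)k$, or after $\Phi_{\max}+1$ rounds.

Let $W_0$ be good. In the first case of Lemma~\ref{lem:dichotomy}, the round returns a successful set with probability at least $1/4$. In the second case, it passes to a good state of potential at least $\Phi(W_0)+t_j$ with probability at least
\[
2^{-j-1}\cdot\kappa2^{-j}\cdot\frac{4^{-t_j^2/m_j}}{t_j+1}\ \ge\ 2^{-\gamma t_j},
\]
by~\eqref{eq:t} and $t_j/m_j\le\gamma/4$. By downward induction on the potential, the algorithm succeeds from $W_0$ within $\Phi_{\max}-\Phi(W_0)+1$ rounds with probability at least $\frac14 2^{-\gamma(\Phi_{\max}-\Phi(W_0))}$. Since $\gamma\Phi_{\max}\le\eps k$, the lemma follows.
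\end{proof}

\section{Exact Containers}\label{sec:exact}

Our aim in this section is the following theorem.

\begin{theorem}\label{thm:container}
Fix $q$ and $\eps>0$. There are constants $c,k_1,\delta>0$ and a randomised polynomial-time algorithm with the following property. Given an instance, an integer $k\ge k_1$ and a feasible set $Z$ with $|Z|\le k$, it returns a set $C^*\supseteq Z$ with $|C^*|\le ck$. With probability at least $\delta2^{-\eps k}$, the set $C^*$ contains an optimal deletion set.
\end{theorem}

Iterating Lemma~\ref{lem:enlarge} to the end would not keep the size linear. We stop after a constant number of iterations and find the remaining variables in another way.

\subsection{Questions with few negative answers}
Let $R$ be an optimal region, and let $X=X(R)$ have size at most $k$. Let $C\subseteq V$ and $A\subseteq R\cap L_C$. Write $H$ for the subgraph of the implication graph induced by $A\cup L_{V\setminus C}$. Let $X_A$ be the set of variables $x\in X\setminus C$ for which some path in $H$ starts in $A$, ends in a literal of $x$, and has all its other literals in $R$.

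\begin{lemma}\label{lem:questions}
There is a deterministic polynomial-time algorithm which is given $C$ and $A$, and may ask whether a chosen literal lies in $R$. It asks at most $8qk$ questions and receives at most $2q|X\setminus C|$ negative answers. It returns a set $C''$ of at most $3qk$ variables such that $(X\setminus X_A)\cup C''$ contains an optimal deletion set.
\end{lemma}
\begin{proof}
Put $u=q|X\setminus C|$. For a set $S$ of literals of $H$, let $\partial S$ be the set of its out-neighbours in $H$ which lie outside $S$. For disjoint sets $Y,B$ of literals of $H$, let $\mu(Y,B)$ be the minimum of $|\partial S|$ over all $S\supseteq Y$ disjoint from $B$. This is a minimum vertex cut, and it is non-decreasing in both arguments. By submodularity there is a least and a greatest minimiser.

The algorithm keeps the set $Y$ of literals known to lie in $R$, initially $A$, and the set $B$ of literals known not to, initially empty. It also keeps a set $D$ of variables, initially empty, and a region $W$. Initially $W$ is given by Lemma~\ref{lem:min}, with $T=\emptyset$, as a maximal minimiser of $d$ among the regions containing $A$. A literal of $H$ is \emph{open} if its variable is outside $V(W)\cup D$, and $F$ denotes the set of open literals. Repeat the following.
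\begin{enumerate}
\item If $\mu(Y,B\cup\{w\})>\mu(Y,B)$ for some $w\in F\setminus B$, ask about $w$.
\item Otherwise, let $S$ be the greatest minimiser for $\mu(Y,B\cup F)$. If $\partial S\subseteq B$, stop and return $C''=V(N(W))\cup V(B)$. If not, ask about some $w\in\partial S\setminus B$.
\end{enumerate}
On a negative answer, add $w$ to $B$. On a positive answer, add $w$ to $Y$, and if $w$ is open, do one of two things. If $w$ has a rival in $I(W)$, add its variable to $D$. Otherwise replace $W$ by a maximal minimiser of $d$ among the regions which contain $W\cup\{w\}$ and avoid $L_D$. In both cases $w$ ceases to be open, so $Y$ stays disjoint from $B\cup F$. The set $F$ only shrinks.

\begin{claim}\label{cl:positive}
At all times $W\circ R$ is optimal and $d(W)\le qk$. At most $(q+1)k$ open literals receive a positive answer.
\end{claim}
\begin{proof}
Initially $d(W)\le d(W\cap R)$ and $d(W)\le d(R)\le qk$, so Lemma~\ref{lem:exchange} applies. A variable of $D$ has no literal in $W$, and its literal in $R$ has a rival in $I(W)$. Hence $D\subseteq X(W\circ R)$, and $|D|\le k$.

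Suppose that $W$ is replaced by $W'$ on account of $w$. The optimal region $R'=W\circ R$ contains $W\cup\{w\}$ and avoids $L_D$. Thus $d(W')\le d(R')\le qk$ and $d(W')\le d(W'\cap R')$. By Lemma~\ref{lem:exchange}, $W'\circ R'$ is optimal, and it equals $W'\circ R$ because $W\subseteq W'$. Finally, $d(W')>d(W)$ since $W$ was a maximal minimiser. So $W$ is replaced at most $qk$ times.
\end{proof}

\begin{claim}\label{cl:negative}
At all times $\mu(Y,B)\le u$. Each of the two rules leads to at most $u$ negative answers.
\end{claim}
\begin{proof}
By~\eqref{eq:exit}, a literal of $H$ which is implied by $R$ and lies outside $R$ belongs to $L_{X\setminus C}$. Taking for $S$ the literals of $R$ in $H$ shows that $\mu(Y,B)\le u$. A negative answer under the first rule increases $\mu(Y,B)$, so there are at most $u$ of these.

Let $S_1,S_2$ be the sets used in two consecutive applications of the second rule. Between them $Y$ grows, and $B\cup F$ gains at most one literal, which lies in $\partial S_1$. So $S_1\cap S_2$ competes in the first minimisation and $S_1\cup S_2$ in the second. By submodularity $S_1\cup S_2$ is a minimiser for the second, and hence $S_1\subseteq S_2$. It follows that a literal which receives a negative answer under the second rule lies in $\partial S\setminus R$ for every later set $S$.

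It remains to bound $|\partial S\setminus R|$. The set $S\cap R$ competes with $S$, and $\partial(S\cap R)\subseteq(\partial S\cap R)\cup L_{X\setminus C}$. Therefore $|\partial S|\le|\partial S\cap R|+u$.
\end{proof}

We have yet to count the positive answers on literals which are not open. These occur under the second rule. Whenever the first rule does not apply, the least minimiser for $\mu(Y,B)$ avoids every open literal, so $\mu(Y,B\cup F)=\mu(Y,B)$. A positive answer on a literal which is not open leaves $B$ and $F$ unchanged, and it increases $\mu(Y,B\cup F)$ because $S$ was the greatest minimiser. So either it also increases $\mu(Y,B)$, or the next question comes from the first rule. By the two claims, the former happens at most $u$ times and the latter at most $(q+1)k+u$ times. The total number of questions is thus at most $2(q+1)k+4u\le8qk$. Also $|C''|\le qk+2u\le3qk$.

Finally, let $x\in X_A$, and consider its path at the time when the algorithm stops. The path starts in $S$, and $\partial S\subseteq B$ is disjoint from $R$. So its last literal lies in $B$ or in $S$. In the first case $x\in C''$. In the second case that literal is not open, and since $D\subseteq V(R)$ we get $x\in V(W)$. By~\eqref{eq:comp} and Claim~\ref{cl:positive}, $X(W\circ R)$ is an optimal deletion set contained in $(X\setminus X_A)\cup C''$.
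\end{proof}

\subsection{Combining the two stages}
We use two nested approximate containers. The smaller makes the answers cheap to guess, and the larger does the same for the set $A$.

\begin{proof}[Proof of Theorem~\ref{thm:container}]
Let $h$ be the binary entropy function. For $\theta\le1/2$, an $N$-element set has at most $2^{h(\theta)N}$ subsets of size at most $\theta N$.

Choose $\eta\in(0,1)$ with $8q\,h(\eta/4)\le\eps/4$, and an integer $p$ with $(5/8)^p\le\eta$. Starting from $Z$, apply Lemma~\ref{lem:enlarge} $p$ times, with parameters $\eta$ and $\eps/(4p)$. This gives a set $C$ with $|C|\le ak$, for a constant $a\ge1$. Now choose $\eta'\in(0,1/2)$ with $qa\,h(\eta'/(qa))\le\eps/4$, and $p'$ with $(5/8)^{p'}\le\eta'$. Starting from $C$, apply the lemma $p'$ more times, with parameters $\eta'$ and $\eps/(4p')$. This gives $C'\supseteq C$ of size $O(k)$.

Each application keeps the part of the deletion set which is already covered, and all optimal deletion sets have the same size. Hence, with probability at least $4^{-p-p'}2^{-\eps k/2}$, there is an optimal region $R$ whose deletion set $X$ satisfies both
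\[
|X\setminus C|\le\eta k\qquad\text{and}\qquad|X\setminus C'|\le\eta'k.
\]
Apply Lemma~\ref{lem:link} to $C$ and $R$, and let $A$ consist of the first literals of the paths $P_x$ with $x\in X\setminus C'$. Then $|A|\le\eta'k$ and $X\setminus C'\subseteq X_A$.

The algorithm guesses $A$ uniformly among the subsets of $L_C$ of size at most $\eta'k$. It also guesses the positions of the negative answers in Lemma~\ref{lem:questions}, uniformly among the subsets of $[8qk]$ of size at most $2q\eta k$. Each guess is right with probability at least $2^{-\eps k/4}$. It runs the algorithm of that lemma with the guessed answers and returns $C^*=C'\cup C''$. If the run breaks down or exceeds the stated bounds, it returns $C'$. When the guesses are right, $C^*$ contains $(X\setminus X_A)\cup C''$, and hence an optimal deletion set.
\end{proof}

\section{Subexponential FPT Algorithms}

We now derive the main result.

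\begin{theorem}\label{thm:main}
Fix $q$. For every $\eps>0$, \textsc{0/1/all Deletion} with $q$ labels can be solved by a randomised algorithm in time $O^*(2^{\eps k})$, given an oracle which finds maximum independent sets in graphs with $O_{q,\eps}(k+1)$ vertices. Consequently, by Theorem~\ref{thm:sat}, it can be solved in randomised time $2^{o(k)}n^{O(1)}$. The algorithms have no false positives, and succeed with probability at least $2/3$.
\end{theorem}

It remains to optimise within a container.

\begin{lemma}\label{lem:is}
Given a region $Q$ and a set $C\supseteq X(Q)$, one can find a region whose deletion set is smallest among those contained in $C$, using polynomial time and one maximum independent set computation in a graph with at most $q|C|$ vertices.
\end{lemma}
\begin{proof}
For $\ell\in L_C$, let $K_\ell$ consist of $\ell$ and all literals reachable from it by paths which do not return to $L_C$. Form a graph on those $\ell\in L_C$ for which $K_\ell$ is a region, joining $\ell$ and $\ell'$ when $K_\ell\cup K_{\ell'}$ is not a region.

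If $X(R)\subseteq C$ and $\ell\in R\cap L_C$, then $K_\ell\subseteq R$ by~\eqref{eq:exit}. So $R\cap L_C$ is an independent set of size $|C|-|X(R)|$.

Conversely, let $S$ be independent and put $K=\bigcup_{\ell\in S}K_\ell$. A failure to be a region is witnessed by at most two literals, so $K$ is a region. In particular $|V(S)|=|S|$. The variables of $I(K)\setminus K$ lie in $C\setminus V(K)$. By~\eqref{eq:comp}, $X(K\circ Q)\subseteq C\setminus V(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use iterative compression. Add the variables one at a time, maintaining a region of the current subinstance with at most $k$ deleted variables. After a variable is added, the same region has a deletion set $Z$ with $|Z|\le k+1$. Run the algorithm of Theorem~\ref{thm:container} on $Z$, with parameter $\max\{k+1,k_1\}$, independently $O(2^{\eps k}\log n)$ times. Apply Lemma~\ref{lem:is} to each output and keep the best region. Reject if it deletes more than $k$ variables. Each step finds an optimal region with probability at least $1-1/(3n)$, which proves the first statement.

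By Theorem~\ref{thm:sat}, each oracle call takes time $2^{o(k)}$ when $q$ and $\eps$ are fixed. The total time is therefore at most $g(q,\eps)\,2^{2\eps k}n^{O(1)}$, where $g$ is computable and the exponent of $n$ is an absolute constant. Letting $\eps$ tend to zero slowly enough with $k$ gives a single algorithm with running time $2^{o(k)}n^{O(1)}$.
\end{proof}

\subsection{Implications}

\begin{corollary}\label{cor:apps}
By Theorem~\ref{thm:sat}, each of the following problems has a randomised $2^{o(k)}n^{O(1)}$-time algorithm, in both its vertex- (or variable-) deletion and its edge- (or clause-) deletion version.
\begin{enumerate}
\item \textsc{Unique Label Cover} over any fixed label set.
\item \textsc{Group Feedback Vertex Set} over any fixed finite group. This includes \textsc{Odd Cycle Transversal} and \textsc{Edge Bipartization}.
\item \textsc{Almost 2-SAT}.
\item \textsc{Multiway Cut} with any fixed number of terminals.
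\end{enumerate}
\end{corollary}
\begin{proof}
We begin with vertex deletion. \textsc{Unique Label Cover} is the case in which all binary constraints are permutations. In GFVS the labels are the group elements, and an edge $uv$ with label $g$ imposes the permutation $(v=ug)$. For \textsc{Almost 2-SAT} take $q=2$; a 2-clause has the form $(u=\alpha\lor v=\beta)$, and a unit clause is a list. For \textsc{Multiway Cut}, use one label per terminal and an equality for each edge, and replace each terminal by $k+1$ copies whose list is its own label.

For edge deletion we use a standard reduction. Replace each variable by $k+1$ copies, pairwise constrained to be equal. For each constraint on $u,v$, add a variable which must equal every copy of $u$ and must satisfy the constraint with every copy of $v$. For a deletable unit clause on $u$, add a variable which must equal every copy of $u$ and has the corresponding list. After $k$ deletions some copy of each variable survives, and the survivors agree. So only deletions of the added variables matter, and these correspond to deletions of constraints.
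\end{proof}

\textsc{Vertex Cover} is the special case of \textsc{0/1/all Deletion} with $q=2$ in which each edge carries both an equality and a disequality. By~\cite{IPZ}, a $2^{o(k)}n^{O(1)}$-time algorithm for it gives a subexponential algorithm for 3-SAT. Thus, independently of Theorem~\ref{thm:sat}, for each fixed $q\ge2$ the problem has randomised $O^*(2^{\eps k})$-time algorithms for all $\eps>0$ if and only if the randomised form of ETH fails.

\section{Oracle-Access Groups}

In the oracle model of~\cite{IWY}, an algorithm handles group elements only by multiplying them, inverting them, requesting the identity, and testing equality. We show that Corollary~\ref{cor:apps} does not extend to this model. The construction adapts the doubled cycle which Lee and Wahlstr\"om~\cite{LW} use for biased graphs, and the counting is the usual one for generic groups~\cite{Shoup}.

\begin{theorem}\label{thm:oracle}
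Let $k\ge3$. A randomised algorithm which decides \textsc{Group Feedback Vertex Set} in the oracle model with error at most $1/3$ must make at least $2^k/3$ equality tests in the worst case. This holds even for the group $\Z_2^{k+1}$ and graphs with $O(k^2)$ vertices.
\end{theorem}
\begin{proof}
Let $e_1,\ldots,e_{k+1}$ be a basis of $\Z_2^{k+1}$, let $E$ be the span of $e_1,\ldots,e_k$, and let $\tau$ be a group element. Take disjoint sets $J_1,\ldots,J_k$ of $k+1$ vertices each, with indices modulo $k$. For each $i$, add vertices $a_i$ and $b_i$, both adjacent to all of $J_i\cup J_{i+1}$. Put $\tau_1=\tau$ and $\tau_i=0$ for $i>1$. Label the edges from $a_i$ and $b_i$ to $J_i$ by $0$, those from $a_i$ to $J_{i+1}$ by $\tau_i$, and those from $b_i$ to $J_{i+1}$ by $\tau_i+e_i$.

A set of $k$ vertices misses a vertex of each $J_i$. If it also misses both $a_i$ and $b_i$, it leaves a 4-cycle with label $e_i\ne0$. So a solution consists of exactly one vertex from each pair $\{a_i,b_i\}$. The remaining graph has a consistent labelling if and only if $\tau$ is the sum of those $e_i$ for which $b_i$ remains. Hence the instance is positive if and only if $\tau\in E$.

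Every element which the algorithm holds is a formal sum of $e_1,\ldots,e_k$ and $\tau$. So an equality test either has an outcome independent of $\tau$, or asks whether $\tau$ equals one particular element of $E$. Fix the random bits of an algorithm which makes at most $N$ tests. Its run on the negative instance $\tau=e_{k+1}$ coincides with its run on all but at most $N$ of the $2^k$ positive instances. Its acceptance probabilities on the negative instance and on a uniformly random positive instance therefore differ by at most $N/2^k$. They must differ by at least $1/3$.
\end{proof}

\section{Conclusions and open problems}

We have shown that deletion problems for 0/1/all constraints over a fixed label set have containers of linear size, and that these can be found in subexponential time. Given the new algorithms for 3-SAT, the single-exponential running times obtained by LP-branching can therefore be lowered to $2^{o(k)}$ over every fixed label set, although not for groups given by an oracle.

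Several questions remain. Our algorithms are randomised, and the constant $c$ in Theorem~\ref{thm:container} grows extremely fast as $\eps$ decreases, so the saving in the exponent is far smaller than that of Theorem~\ref{thm:sat}. Can the construction be derandomised, and can $c$ be made polynomial in $1/\eps$?

We also do not know whether \textsc{Subset Feedback Vertex Set}, or \textsc{Multiway Cut} with an unbounded number of terminals, can be solved in time $2^{o(k)}n^{O(1)}$. Theorem~\ref{thm:oracle} does not apply to them, but both our containers and the final reduction use the bound on the number of labels. Finally, the complexity of GFVS in the oracle model lies between $2^k$ and $4^k$, up to polynomial factors, and the correct base is open.

\end{document}
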